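\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\HD}{\mathcal D}
\newcommand{\HN}{\mathcal N}
\newcommand{\up}{\mathrm{up}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{On the zero sets of Bloch functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for a sequence in the unit disc to be the zero set of a Bloch function. The condition is the positivity of a dyadic gauge, which depends only on the Blaschke sums of the sequence over the upper halves of Carleson tents and is decided by an explicit monotone iteration. The proof rests on a two-sided formula for the Bloch seminorm in terms of the canonical factorization. As applications, we show that radii $t_1\le t_2\le\cdots$ are the moduli of a Bloch zero set if and only if $\prod_{k\le n}t_k^{-1}=O(\sqrt{\log n})$, whereas for random arguments the Blaschke condition is necessary and sufficient. We also characterize the cyclic vectors of the little Bloch space and the bounded weak-star cyclic vectors of the Bloch space.
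\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{aim} of this paper is to determine the zero sets of the Bloch space
$$
\B:=\Bigl\{f\in\operatorname{Hol}(\D):\ \|f\|_*:=\sup_{z\in\D}(1-|z|^2)|f'(z)|<\infty\Bigr\}.
$$
This is the largest of the M\"obius invariant spaces $Q_K$, and it equals $\mathcal Q_p$ for $p>1$; see \cite{WZ}. The study of its zero sets goes back at least to Anderson, Clunie and Pommerenke \cite{ACP} in 1974. They need not satisfy the Blaschke condition, and to our knowledge no characterization of them has been available.

Our starting point is the work of Hu, Luo, Xiao and Zhou \cite{HLXZ}. Following \cite{HZ1,HZ2}, they describe the operator $\frac d{dz}:Q_K\to L^q(W\,dA)$ by a dyadic gauge, and at the endpoint $q=0$ they estimate geometric means of $|f'|$. Geometric means of $|f|$ govern the zeros of $f$, through Jensen's formula. We show that their localizations to dyadic arcs also determine the Bloch seminorm, and this leads to a gauge that detects zero sets. It allows us in addition to
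\begin{enumerate}
\item[$\bullet$] describe in closed form the moduli of Bloch zero sets, and the Bloch zero sets with random arguments (Theorem~\ref{moduli});
\item[$\bullet$] characterize the cyclic vectors of the little Bloch space, and the singular inner functions that are weak-star cyclic in $\B$ (Theorem~\ref{cyclic}).
\end{enumerate}

We first fix the notation. Let $\sigma$ be normalized arc length on $\T=\partial\D$, and let $dA$ be normalized area. Arcs have the form $I=\{e^{ix}:\alpha\le x<\beta\}$, and $|I|:=\sigma(I)$. Put
$$
Q_I:=\{\rho\zeta:\zeta\in I,\ 1-|I|\le\rho<1\},\qquad
Q_I^{\up}:=\{z\in Q_I:|z|<1-|I|/2\}.
$$
Let $\HD$ be a dyadic system on $\T$, that is, any rotation of the standard one. The two children of $I\in\HD$ are $I_-$ and $I_+$. Let $\HN(I)$ consist of the dyadic arcs that contain $I$, together with their neighbours of equal length. It has at most three members of each length, so that $\sum_{J\in\HN(I)}|I|/|J|<6$. For a sequence $r=\{r_I\}_{I\in\HD}$ of positive numbers, set
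$$
D_I(r):=\sum_{J\in\HN(I)}\frac{|I|}{|J|}\log^+\frac{r_I}{r_J},
\qquad
[r]:=\sup_{I\in\HD}\,r_I\bigl(1-e^{-D_I(r)/6}\bigr).
$$
Thus $[\lambda r]=\lambda[r]$ for $\lambda>0$, and $[r]\simeq\sup_Ir_I\min\{1,D_I(r)\}$. Constants in $\lesssim$ and $\simeq$ are absolute unless stated otherwise.

Let $Z$ be a sequence in $\D$ with no accumulation point in $\D$. Repetitions stand for multiplicities. Define
$$
\ell(a):=\min\Bigl\{1,\log\frac1{|a|}\Bigr\},\qquad
m_I:=\frac1{|I|}\sum_{a\in Z\cap Q_I^{\up}}\ell(a).
$$
We call a positive sequence $r$ \emph{$Z$-admissible} if $[r]\le1$ and
\begin{equation}\label{J}
r_I\le e^{-m_I}\sqrt{r_{I_-}r_{I_+}},\qquad I\in\HD.
\end{equation}
The \emph{Jensen gauge} of $Z$ is
$$
\Gamma(Z):=\sup\{r_\T:\ r\text{ is $Z$-admissible}\},\qquad\sup\emptyset:=0.
$$
The admissible sequences are exactly the fixed points of the map
\begin{equation}\label{T}
(T_Zr)_I:=\min\Bigl\{r_I,\ \ e^{-m_I}\sqrt{r_{I_-}r_{I_+}},\ \ 1+r_Ie^{-D_I(r)/6}\Bigr\}.
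\end{equation}
The main theorem reads as follows.

\begin{thm}\label{main}
Let $\HD$ be any dyadic system, and let $s_I:=1/|I|$. The following are equivalent.
\begin{itemize}
\item[(i)] $Z$ is a Bloch zero set, that is, the exact zero sequence of some $f\in\B$.
\item[(ii)] Some $f\in\B$, $f\not\equiv0$, vanishes on $Z$.
\item[(iii)] $\Gamma(Z)>0$.
\item[(iv)] The non-increasing sequence $(T_Z^ns)_\T$, $n=1,2,\dots$, has a positive limit.
\end{itemize}
Moreover, if $Z\subseteq\{|z|\ge1/e\}$, then
\begin{equation}\label{extremal}
\sup\bigl\{|f(0)|:\ \|f\|_*\le1,\ f\text{ vanishes on }Z\bigr\}\simeq\Gamma(Z).
\end{equation}
\end{thm}

\begin{rem}
\begin{enumerate}
\item Condition (iv) is an iteration rather than a single series, but it involves no unknown function or sequence. The number $(T_Z^ns)_\T$ is obtained in finitely many elementary operations from the points of $Z$ in $\{|z|<1-2^{-n}\}$.
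\item Being a Bloch zero set depends only on the numbers $m_I$, and is preserved when they decrease. Thus one may pass to a subsequence, or replace the points in each $Q_I^{\up}$ by any others with the same $\ell$-sum.
\item The closest earlier results \cite{ACP,U,GNW} give necessary conditions and examples. For Bergman and growth spaces there are the density theorems of Korenblum \cite{K} and Seip \cite{S} and the harmonic majorant criterion of Luecking \cite{L}. These concern norms that are monotone in $|f|$, which the Bloch norm is not. For recent work on the Dirichlet space, at the other end of the $\mathcal Q_p$-scale, see \cite{BEK,HR}.
\end{enumerate}
\end{rem}

The link between functions and sequences is our second result. Let $P_z(\zeta)$ be the Poisson kernel, let $\varphi_z(a):=\frac{z-a}{1-\bar za}$, and let $Z(f)$ be the zero sequence of $f$. If $f\not\equiv0$ lies in the Nevanlinna class $N$, its canonical factorization gives a finite real measure $\nu_f$ on $\T$ such that
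\begin{equation}\label{PJ}
\log|f(z)|=\int_\T P_z\,d\nu_f-\sum_{a\in Z(f)}\log\frac1{|\varphi_z(a)|}.
\end{equation}
Define
$$
w_I(f):=\frac1{|I|}\Bigl(\nu_f(I)-\sum_{a\in Z(f)\cap Q_I}\ell(a)\Bigr),\qquad r_I(f):=e^{w_I(f)}.
$$
By additivity, $r(f)$ satisfies \eqref{J} with equality for $Z=Z(f)$.

\begin{thm}\label{norm}
For every $f\in N$, $f\not\equiv0$, and every dyadic system,
$$
\|f\|_*\simeq[r(f)],
$$
the value $\infty$ being allowed.
\end{thm}

\begin{rem}
Theorem~\ref{norm} does for $\B$ what Carleson's formula \cite{C} does for the Dirichlet space. Its closest predecessor is Bishop's description \cite{Bi} of the bounded functions in the little Bloch space, which uses essentially the same masses of Carleson tents. It is also a multiplicative counterpart of the correspondence between Bloch functions and dyadic martingales \cite{M}. The terms of $D_I$ with $|J|\gg|I|$ reflect the fact that a heavy cluster of zeros makes a function small on a whole horodisc.
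\end{rem}

\subsection{Application I: The moduli of Bloch zero sets}

Girela, Nowak and Waniurski \cite{GNW} proved that the moduli of a Bloch zero set obey \eqref{GNW} below. We show that they obey no other restriction, and that for typical arguments the answer is quite different.

\begin{thm}\label{moduli}
Let $0<t_1\le t_2\le\cdots<1$ and $t_k\to1$.
\begin{itemize}
\item[(i)] There exist $\zeta_k\in\T$ such that $\{t_k\zeta_k\}$ is a Bloch zero set if and only if
\begin{equation}\label{GNW}
\prod_{k=1}^n\frac1{t_k}=O\bigl(\sqrt{\log n}\,\bigr),\qquad n\to\infty.
\end{equation}
\item[(ii)] Let the $\zeta_k$ be independent and uniformly distributed on $\T$. Then $\{t_k\zeta_k\}$ is a Bloch zero set with probability one if $\sum(1-t_k)<\infty$, and with probability zero otherwise.
\end{itemize}
\end{thm}

Particular Bloch functions with many zeros were constructed in \cite{U,GNW}. The point of (i) is that every sequence allowed by \eqref{GNW} occurs. Part (ii) contrasts with the Bergman spaces, where random sequences violating the Blaschke condition can be zero sets \cite{LB,Bo}.

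Part (i) also explains why Theorem~\ref{main} needs the exact masses $m_I$. Take $\log(1/t_k)=1/(2(k+2)\log(k+2))$. These radii carry a Bloch zero set, while for $\varepsilon>0$ the radii $t_k^{1+\varepsilon}$ carry none. Hence no characterization can be stable under uniformly small hyperbolic displacements.

\subsection{Application II: Characterization of cyclic vectors}

Let $\B_0$ be the closure of the polynomials in the norm $|f(0)|+\|f\|_*$, so that $\B=\B_0^{**}$. A function $f\in\B$ is \emph{weak-star cyclic} if its polynomial multiples are weak-star dense in $\B$. For $f\in\B_0$ this is the same as cyclicity in $\B_0$, by the Hahn--Banach theorem. Such functions have no zeros. Brown and Shields \cite{BS} proved that outer Bloch functions are weak-star cyclic, and Anderson, Fern\'andez and Shields \cite{AFS} found cyclic singular inner functions. Limani and Nicolau \cite{LN} showed that the theory departs substantially from that of the Bergman spaces.

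Write $f_\rho(z):=f(\rho z)$. For a zero-free $f\in\B$, put
\begin{equation}\label{sf}
s_I(f):=\lim_{j\to\infty}\exp\Bigl(\frac1{|I|}\int_I\log|f_{\rho_j}|\,d\sigma\Bigr),\qquad I\in\HD,
\end{equation}
along any sequence $\rho_j\to1^-$ for which all these limits exist. Such sequences exist, and the limits are positive and finite, by Lemma~\ref{limit}.

\begin{thm}\label{cyclic}
Let $f\in\B_0\cup H^\infty$ be zero-free. Then $f$ is weak-star cyclic if and only if
$$
\lim_{M\to\infty}\ \lim_{n\to\infty}\bigl(T_\emptyset^n(Ms(f))\bigr)_\T=\infty.
$$
\end{thm}

For the singular inner function with measure $\mu$, the input is $s_I=e^{-\mu(I)/|I|}$, provided that no dyadic endpoint is an atom of $\mu$. We do not treat unbounded functions outside $\B_0$.

\medskip

Section~\ref{s2} proves Theorem~\ref{norm}, and Section~\ref{s3} deduces Theorem~\ref{main}. The two applications occupy Sections~\ref{s4} and~\ref{s5}.

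\section{Proof of Theorem~\ref{norm}}\label{s2}

Let $z_I$ be the midpoint of $I$ multiplied by $1-|I|$, and let $\widehat I$ be the parent of $I$. Join each dyadic arc by an edge to its parent and to its neighbours of equal length, and let $d(I,L)$ be the graph distance. Put $\Delta(I,L):=|I|+|L|+\operatorname{dist}(I,L)$, with distance measured by $\sigma$. Climbing from $I$ and $L$ to the scale $\Delta(I,L)$ gives the first of the estimates
\begin{equation}\label{dist}
d(I,L)\lesssim1+\log\frac{\Delta(I,L)^2}{|I||L|},\qquad
|f(z_I)-f(z_L)|\lesssim\|f\|_*\,d(I,L).
\end{equation}
The second is obtained edge by edge. Also, $d(I,J)\le1+\log_2(|J|/|I|)$ for $J\in\HN(I)$, and $d(I,L)\lesssim1$ if $|\varphi_z(a)|\le1/2$ for some $z\in Q_I^{\up}$ and $a\in Q_L^{\up}$.

Three lemmas are needed.

\medskip
\noindent$\bullet$ The first collects the local properties of admissible sequences.

\begin{lem}\label{lip}
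If $r$ is $Z$-admissible, then
\begin{itemize}
\item[(a)] $|r_I-r_L|\le12\,d(I,L)$ for all $I,L\in\HD$;
\item[(b)] $r_I\le19$ if $Q_I^{\up}$ meets $Z$;
\item[(c)] $D_I(r)\le12/r_I$ if $r_I\ge2$.
\end{itemize}
\end{lem}

\begin{proof}
Let $J$ be the parent or a neighbour of $I$, with $r_J<r_I$. Then $D_I(r)\ge\frac12\log(r_I/r_J)$, so
$$
1\ge r_I\bigl(1-(r_J/r_I)^{1/12}\bigr)\ge(r_I-r_J)/12.
$$
If $J$ is a child of $I$, then \eqref{J} gives $r_I\le\max r_{I_\pm}\le r_J+12$. This proves (a). In case (b) we have $m_I\ge1/2$, because $\ell(a)\ge1-|a|$. Hence $r_I\le e^{-1/2}(r_I+12)$. Finally, (c) follows from $e^{-D_I(r)/6}\ge1-1/r_I$.
\end{proof}

\noindent$\bullet$ The second places $\log|f(z)|$ between two combinations of the numbers $w_L(f)$.

\begin{lem}\label{kernel}
There are absolute constants $c_0,C_0>0$ with the following property. For each $I\in\HD$ and $z\in Q_I^{\up}$ there are numbers $\pi_L,\pi'_L\ge0$, $L\in\HD$, such that
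\begin{equation}\label{moment}
\sum_L(\pi_L+\pi'_L)(1+d(I,L))\lesssim1,
\end{equation}
and such that every $f\in N$, $f\not\equiv0$, satisfies
\begin{equation}\label{upper}
\log|f(z)|\le c_0\sum_{J\in\HN(I)}\frac{|I|}{|J|}w_J(f)+\sum_L\pi_Lw_L(f).
\end{equation}
If $f$ has no zeros in $\{|\varphi_z|<1/2\}$, then also
\begin{equation}\label{lower}
\log|f(z)|\ge C_0\sum_{J\in\HN(I)}\frac{|I|}{|J|}w_J(f)-\sum_L\pi'_Lw_L(f).
\end{equation}
In each inequality the coefficients on the right, taken with their signs, add up to $1$.
\end{lem}

\begin{proof}
Put $\delta(a):=1-|\varphi_z(a)|^2=(1-|z|^2)(1-|a|^2)/|1-\bar za|^2$ and
$$
P^-(a):=\frac{\delta(a)}{2\ell(a)},\qquad P^+(a):=(1+2\delta(a))P^-(a).
$$
We have $\log\frac1{1-\delta}\ge\delta$, and $\log\frac1{1-\delta}\le\delta+2\delta^2$ for $\delta\le3/4$. Therefore
\begin{equation}\label{green}
\ell(a)P^-(a)\le\log\frac1{|\varphi_z(a)|}\le\ell(a)P^+(a),
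\end{equation}
where the second inequality requires $|\varphi_z(a)|\ge1/2$. The function $(1-|a|^2)/(2\ell(a))$ extends to a positive Lipschitz function on $\overline\D$, equal to $1$ on $\T$. Hence $P^\pm$ extend continuously to $\overline\D$, coincide with $P_z$ on $\T$, and satisfy
$$
P^\pm(a)\simeq\frac{|I|}{|1-\bar za|^2},\qquad
|\nabla P^\pm(a)|\lesssim\frac{|I|}{|1-\bar za|^3}\quad\text{a.e.}
$$

Write $Q_L^*:=Q_L\cup L$ and
$$
P^0:=\sum_{J\in\HN(I)}\frac{|I|}{|J|^2}\one_{Q_J^*}.
$$
If $J$ is the smallest member of $\HN(I)$ with $a\in Q_J^*$, then $P^0(a)\simeq|I|/|J|^2$ and $|1-\bar za|\simeq|J|$. Thus $P^0\simeq P^\pm$, and we can fix $c_0,C_0$ such that both
$$
P^--c_0P^0\qquad\text{and}\qquad C_0P^0-P^+
$$
are nonnegative on $\overline\D$.

Let $g$ be the first of these two functions. Set $g_L:=\inf_{Q_L^*}g$ and
$$
\pi_\T:=g_\T,\qquad\pi_L:=|L|(g_L-g_{\widehat L})\quad(L\ne\T).
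$$
Define $\pi'_L$ in the same way from the second function. What follows applies to both. Since $\HN(I)$ is closed under taking parents, $P^0$ is constant on $Q_L^*$ whenever $L\notin\HN(I)$. Telescoping and the continuity of $P^\pm$ give
\begin{equation}\label{tele}
\sum_L\frac{\pi_L}{|L|}\one_{Q_L^*}\le g\quad\text{on }\overline\D,\qquad\text{with equality on }\T.
\end{equation}
Substituting \eqref{green} and \eqref{tele} into \eqref{PJ} yields \eqref{upper} and \eqref{lower}. The series converge absolutely, because $g$ is bounded and $\|\nu_f\|+\sum\ell(a)<\infty$. The coefficients add up to $\int P_z\,d\sigma=1$.

To prove \eqref{moment}, we check that
$$
\pi_L\lesssim\frac{|I||L|^2}{\Delta(I,L)^3}.
$$
If $L=\T$ or $\widehat L\in\HN(I)$, then $\Delta(I,L)\simeq|L|$ and $\pi_L\le|L|g(z_L)\lesssim|I|/|L|$. Otherwise $P^0$ is constant on $Q_{\widehat L}^*$, and $|1-\bar za|\gtrsim\Delta(I,L)$ there, so the gradient bound applies.

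Now fix $|L|=2^k|I|$, where $k\in\mathbb Z$, and let $\lambda:=\max\{|I|,|L|\}$. For $j\ge0$ there are $O(2^j\lambda/|L|)$ arcs of this length with $2^j\lambda\le\Delta(I,L)<2^{j+1}\lambda$. By \eqref{dist}, they contribute $O(4^{-j}2^{-|k|}(1+j+|k|))$ to \eqref{moment}. This is summable in $j$ and $k$.
\end{proof}

\noindent$\bullet$ The third is a local Jensen inequality with an additive error. Its proof starts from Green's identity on a rectangle, as does Littlewood's classical lemma on zeros.

\begin{lem}\label{local}
If $f\in\B\cap N$, $f\not\equiv0$, then $r_I(f)\le|f(z_I)|+C\|f\|_*$ for every $I\in\HD$.
\end{lem}

\begin{proof}
We may assume that $\|f\|_*\le1$ and, by \eqref{J} and \eqref{dist}, that $|I|\le1/2$.

Both sides of the inequality are continuous under small clockwise rotations of $I$, since arcs are half-open. So we may assume that no dyadic endpoint is an atom of $\nu_f$ or has the form $a/|a|$ with $a\in Z(f)$. Then $w_I(f_\rho)\to w_I(f)$ as $\rho\to1^-$. Indeed, the integral over $I$ of the first term in \eqref{PJ}, taken at $z=\rho\zeta$, tends to $\nu_f(I)$. The second term tends to $0$ in $L^1(\sigma)$, and the $\ell$-sums converge by monotone convergence. As $\|f_\rho\|_*\le1$, we may therefore also assume that $f$ is holomorphic near $\overline\D$ and has no zeros on $\T$. Let $\Lambda:=|f(z_I)|$.

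\smallskip
\noindent\emph{Case 1: $\Lambda\ge4$.}
Put $F(x+iy):=f(e^{i(x+iy)})$, so that $|F'(x+iy)|\le1/(2y)$. The tent $Q_I$ corresponds to the rectangle $[\alpha,\beta)\times(0,h]$, where
$$
\beta-\alpha=2\pi|I|,\qquad|I|\le h=\log\frac1{1-|I|}\le2|I|.
$$
In this rectangle $\ell$ corresponds to $y$. Green's identity for $u:=\log(|F|/\Lambda)$ and $y$ gives
\begin{equation}\label{rect}
2\pi|I|\bigl(w_I(f)-\log\Lambda\bigr)
=\int_\alpha^\beta(u-hu_y)(x,h)\,dx-\int_0^hy\bigl(u_x(\beta,y)-u_x(\alpha,y)\bigr)\,dy.
\end{equation}
On the top side $|F-f(z_I)|\le2$. Thus $|F|\ge\Lambda/2$ there, and the first integral is $O(|I|/\Lambda)$.

To treat the side $x=\alpha$, consider
$$
g(\lambda):=\frac{F(\alpha+ih-ih\lambda)}{F(\alpha+ih)},\qquad\lambda\in\overline\D.
$$
Then $g(0)=1$ and $|g'(\lambda)|\le\Lambda^{-1}(1-\operatorname{Re}\lambda)^{-1}$. Hence $|g(e^{i\theta})-1|\lesssim\Lambda^{-1}\log(2\pi/|\theta|)$ for $|\theta|\le\pi$. If $b$ runs over the zeros of $g$ in $\D$, Jensen's formula gives
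\begin{equation}\label{mass}
\int_\T\bigl|\log|g|\bigr|\,d\sigma+\sum_b\log\frac1{|b|}=2\int_\T\log^+|g|\,d\sigma\lesssim\frac1\Lambda.
\end{equation}
With $k_b(t):=(t-b)^{-1}(1-\bar bt)^{-1}$, the Poisson--Jensen formula yields
$$
\frac{g'(t)}{g(t)}=-2\int_\T k_\zeta(t)\log|g(\zeta)|\,d\sigma(\zeta)+\sum_b(1-|b|^2)k_b(t).
$$
For $b\in\overline\D$ and $0<t<1$, $t\ne b$,
$$
(1-t)|\operatorname{Im}k_b(t)|=\frac{(1-t)(1-t^2)|\operatorname{Im}b|}{|t-b|^2|1-\bar bt|^2}\le\frac{2|\operatorname{Im}b|}{|t-b|^2},
$$
and the integral of the last expression in $t$ is at most $2\pi$. By \eqref{mass},
$$
\int_0^hy|u_x(\alpha,y)|\,dy=h\int_0^1(1-t)\Bigl|\operatorname{Im}\frac{g'(t)}{g(t)}\Bigr|\,dt\lesssim\frac{|I|}\Lambda.
$$
The side $x=\beta$ is identical. So \eqref{rect} gives $r_I(f)\le\Lambda e^{C/\Lambda}\le\Lambda+C'$.

\smallskip
\noindent\emph{Case 2: $\Lambda<4$.}
Let $J$ run over the maximal dyadic subarcs of $I$ with $|f(z_J)|\ge4$. By maximality and \eqref{dist}, $|f(z_J)|\lesssim1$, so $w_J(f)\le C$ by Case 1. On $I\setminus\bigcup J$ we have $|f|\le4$. Discarding the zeros outside $\bigcup Q_J$, we obtain
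$$
|I|w_I(f)\le\sum_J|J|w_J(f)+\bigl|I\setminus\textstyle\bigcup J\bigr|\log4\le C'|I|.
$$
Hence $r_I(f)\lesssim1$.
\end{proof}

\subsection{Proof of Theorem~\ref{norm}: Sufficiency}

Write $r:=r(f)$ and $w:=w(f)$, and suppose that $[r]\le1$. Then $r$ is $Z(f)$-admissible. We claim that
\begin{equation}\label{close}
\bigl||f(z)|-r_I\bigr|\lesssim1,\qquad z\in Q_I^{\up}.
\end{equation}
By Lemma~\ref{lip}(a), $w_L-w_I\le12\,d(I,L)/r_I$. Moreover, \eqref{upper} bounds $|f(z)|$ by a geometric mean of the $r_L$, hence by the corresponding arithmetic mean. By Lemma~\ref{lip}(a) and \eqref{moment}, this is at most $r_I+C$.

For the lower bound we may assume that $r_I$ exceeds a large absolute constant. Then $f$ has no zeros in $\{|\varphi_z|<1/2\}$, by Lemma~\ref{lip}(a),(b). So \eqref{lower} and Lemma~\ref{lip}(c) give
$$
\log|f(z)|-w_I\ge-C_0D_I(r)-\frac{12}{r_I}\sum_L\pi'_L\,d(I,L)\ge-\frac C{r_I}.
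$$
Thus $|f(z)|\ge r_I-C$, and \eqref{close} follows.

We finish with Pavlovi\'c's argument \cite{P}. By \eqref{close} and Lemma~\ref{lip}(a), the function $\lambda\mapsto f(\varphi_z(\lambda/2))$ is bounded on $\D$ by $M:=|f(z)|+C$. The Schwarz--Pick lemma yields
$$
\tfrac12(1-|z|^2)|f'(z)|\le\frac{M^2-|f(z)|^2}M\le2C.
$$
By homogeneity, $\|f\|_*\lesssim[r(f)]$.

\subsection{Proof of Theorem~\ref{norm}: Necessity}

Suppose that $\|f\|_*\le1$. Fix $I\in\HD$ and let $\Lambda:=|f(z_I)|$. By Lemma~\ref{local} and \eqref{dist},
$$
r_L\le\Lambda+C(1+d(I,L)),\qquad L\in\HD.
$$
If $\Lambda\le1$, then $r_I\lesssim1$, which suffices. Otherwise $\log^+(r_L/\Lambda)\lesssim(1+d(I,L))/\Lambda$. Subtract $\log\Lambda$ from both sides of \eqref{upper} at $z=z_I$, and use \eqref{moment}. This gives
$$
c_0\sum_{J\in\HN(I)}\frac{|I|}{|J|}\log^+\frac\Lambda{r_J}
\le c_0\sum_{J\in\HN(I)}\frac{|I|}{|J|}\log^+\frac{r_J}\Lambda+\sum_L\pi_L\log^+\frac{r_L}\Lambda
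\lesssim\frac1\Lambda.
$$
Since also $\log^+(r_I/\Lambda)\lesssim1/\Lambda$, we get $D_I(r)\lesssim1/\Lambda$, and so $r_ID_I(r)\lesssim1$. Hence $[r(f)]\lesssim\|f\|_*$. \qed

\section{Proof of Theorem~\ref{main}}\label{s3}

Clearly (i) implies (ii). We prove (iii)$\Rightarrow$(i), (ii)$\Rightarrow$(iii) and (iii)$\Leftrightarrow$(iv), and obtain \eqref{extremal} along the way.

\subsection{Proof of Theorem~\ref{main}: Sufficiency}

Strict inequality in \eqref{J} amounts to additional zeros of fractional multiplicity. The next lemma removes them. It plays the part of Horowitz's division theorem for Bergman spaces \cite{H}.

\begin{lem}\label{excess}
If $r$ is $Z$-admissible, there is a positive sequence $r'\le r$ with $r'_\T=r_\T$ and $[r']\lesssim1$ that satisfies \eqref{J} with equality.
\end{lem}

\begin{proof}
Let
$$
e_L:=\log\frac{e^{-m_L}\sqrt{r_{L_-}r_{L_+}}}{r_L}.
$$
By \eqref{J} and Lemma~\ref{lip}(a), $0\le e_L\le\log(1+12/r_L)$. If $L$ starts at $e^{i\alpha}$, let $\phi_L(e^{ix}):=2\sin^2\frac{x-\alpha}{2|L|}$ on $L$, and $\phi_L:=0$ elsewhere. Then $\phi_L$ has mean $1$ on $L$, and $\sqrt{\phi_L}$ has Lipschitz constant $O(1/|L|)$ on $\T$. Writing $\langle\cdot\rangle_I$ for the mean over $I$, put
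$$
v_I:=\sum_{L\supsetneq I}e_L\langle\phi_L\rangle_I,\qquad r'_I:=r_Ie^{-v_I}.
$$
Then $v\ge0$, $v_\T=0$ and $\frac12(v_{I_-}+v_{I_+})=v_I+e_I$. It remains to bound $[r']$, and only arcs with $r_I\ge48$ need attention.

Fix such an $I$. For $L\in\HN(I)$ with $|L|>|I|$, write
$$
|L|=2^{k_L}|I|,\qquad a_L:=\langle\phi_L\rangle_I^{1/2}.
$$
Sums over $L$ below range over these arcs. Note that $a_L\le\sqrt2$ and $\sum_Le_La_L^2=v_I$. If $J\in\HN(I)$ and $L\supsetneq J$, then $\langle\phi_L\rangle_J^{1/2}\le a_L+C|J|/|L|$. Therefore
$$
(v_J-v_I)^+\lesssim\sum_{L\supsetneq J}e_L\Bigl(a_L\frac{|J|}{|L|}+\frac{|J|^2}{|L|^2}\Bigr).
$$
Multiplying by $|I|/|J|$ and summing over $J$, we find
\begin{equation}\label{Dprime}
D_I(r')\le D_I(r)+C\sum_Le_L2^{-k_L}+C\sum_Le_La_Lk_L2^{-k_L}.
\end{equation}
We have $e_L\le12/r_I+\log^+(r_I/r_L)$. By Lemma~\ref{lip}(c), the first two terms on the right are therefore $O(1/r_I)$.

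Split the last sum at $k_L=r_I/48$. If $k_L\le r_I/48$, then $r_L\ge r_I-12(k_L+1)\ge r_I/2$. So $e_L\le24/r_I$, and these terms contribute $O(1/r_I)$. If $k_L>r_I/48$, then
$$
a_Lk_L2^{-k_L}\le\frac{a_L^2}{r_I}+r_Ik_L^24^{-k_L}\le\frac{a_L^2}{r_I}+C2^{-k_L},
$$
and these terms contribute at most $(v_I+C)/r_I$. Now \eqref{Dprime} gives
$$
r'_ID_I(r')\lesssim e^{-v_I}(1+v_I)\le1,
$$
as required.
\end{proof}

Let $r$ be $Z$-admissible, and take $r'$ from Lemma~\ref{excess}. For $n\ge1$, let $B_n$ be the finite Blaschke product with zeros $Z\cap\{|z|<1-2^{-n}\}$. Let $F_n$ be the outer function of modulus $r'_I$ on each dyadic arc $I$ of length $2^{-n}$, and put
\begin{equation}\label{fn}
f_n:=B_nF_n.
\end{equation}
Then $r_I(f_n)=r'_I$ for $|I|=2^{-n}$. Both sequences satisfy \eqref{J} with equality on longer arcs, so $r_I(f_n)=r'_I$ for all $|I|\ge2^{-n}$.

If $|I|<2^{-n}$, then $r_I(f_n)=r'_{I^*}$, where $I^*$ is the ancestor of $I$ of length $2^{-n}$. Each $J\in\HN(I)$ either belongs to $\HN(I^*)$ or lies in a member of $\HN(I^*)$ of length $2^{-n}$. Hence $D_I(r(f_n))\le7D_{I^*}(r')$. Thus $[r(f_n)]\lesssim1$, and $\|f_n\|_*\lesssim1$ by Theorem~\ref{norm}.

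By Jensen's formula, the first nonzero Taylor coefficient of $f_n$ has modulus $c_Zr_\T$. Here $c_Z>0$ depends only on $Z\cap\{|z|<1/e\}$, and $c_Z=1$ if this set is empty. So a subsequence of $\{f_n\}$ converges locally uniformly to some $f\not\equiv0$ with $\|f\|_*\lesssim1$. By Hurwitz's theorem, $Z(f)=Z$. This proves (iii)$\Rightarrow$(i) and the inequality $\gtrsim$ in \eqref{extremal}.

\subsection{Proof of Theorem~\ref{main}: Necessity}

The next lemma gives (ii)$\Rightarrow$(iii) and the inequality $\lesssim$ in \eqref{extremal}.

\begin{lem}\label{limit}
Let $f\in\B$, $f\not\equiv0$, vanish on $Z$. Every sequence $\rho_j\to1^-$ has a subsequence along which $r(f_{\rho_j})$ converges entrywise to a positive sequence $r$. This sequence satisfies \eqref{J}, $[r]\lesssim\|f\|_*$ and $r_\T\ge|f(0)|$.
\end{lem}

\begin{proof}
Each entry is bounded by Lemma~\ref{local}, so a subsequence converges to some $r\ge0$. If $a\in Z\cap Q_I^{\up}$, then $a/\rho$ is a zero of $f_\rho$ in $Q_I^{\up}$ for $\rho$ close to $1$. Hence $r$ satisfies \eqref{J}. If $cz^k$ is the leading term of $f$ at $0$, Jensen's formula gives $r_\T(f_\rho)\ge|c|(\rho/e)^k$. So $r_\T>0$ and $r_\T\ge|f(0)|$, and all entries are positive by \eqref{J}. Finally, the bound $[r(f_\rho)]\lesssim\|f\|_*$ from Theorem~\ref{norm} passes to the limit, since each $D_I$ involves finitely many entries.
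\end{proof}

\subsection{Proof of Theorem~\ref{main}: The iteration}

The last step is a discrete form of Perron's method.

\begin{lem}\label{perron}
For every positive sequence $s$,
$$
\lim_{n\to\infty}(T_Z^ns)_\T=\sup\{r_\T:\ r\text{ is $Z$-admissible and }r\le s\}.
$$
\end{lem}

\begin{proof}
With $p_J:=|I|/(6|J|)$ we have $\sum_{J\in\HN(I)}p_J<1$ and
$$
r_Ie^{-D_I(r)/6}=r_I^{1-\sum p_J}\prod_{J\in\HN(I)}\min\{r_I,r_J\}^{p_J}.
$$
Thus $T_Z$ preserves order. The iterates $T_Z^ns$ decrease to some $s^\infty\ge0$, and every admissible $r\le s$ satisfies $r=T_Z^nr\le T_Z^ns$. Conversely, $s^\infty$ satisfies \eqref{J}. If $s^\infty_\T>0$, then all its entries are positive, and it is a fixed point of \eqref{T} by continuity.
\end{proof}

If $r$ is admissible, then $r_I\le r_\T+12\log_2(1/|I|)$. So a small multiple of $r$ is admissible and bounded by $1/|I|$. Lemma~\ref{perron} now gives (iii)$\Leftrightarrow$(iv). \qed

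\section{Proof of Theorem~\ref{moduli}}\label{s4}

Blaschke products belong to $\B$, so we may assume that $\sum(1-t_k)=\infty$.

\subsection{Proof of Theorem~\ref{moduli}: Prescribed moduli}

The necessity of \eqref{GNW} is the result of \cite{GNW}. It follows by taking $\rho=1-1/n$ in Jensen's inequality $|f(0)|\prod_{k\le n}(\rho/t_k)\le\|f_\rho\|_{H^2}$ and using the standard bound
\begin{equation}\label{L2}
\|f_\rho\|_{H^2}^2\lesssim|f(0)|^2+\|f\|_*^2\log\frac1{1-\rho}.
\end{equation}
For sufficiency, we start from a zero-free Bloch function with as many atomic singular factors as \eqref{L2} permits. We then exchange the atoms for zeros.

\smallskip
\noindent\emph{Step 1: A covering map.}
Let $f$ be a universal covering map of $\D$ onto $\Omega:=\mathbb C\setminus\mathbb Z[i]$ with $f(0)=(1+i)/2$. The quantity $(1-|z|^2)|f'(z)|$ is the reciprocal of the hyperbolic density of $\Omega$ at $f(z)$. This density is doubly periodic and tends to infinity at the punctures. Hence $f\in\B$, and $(1-|z|^2)|f'(z)|$ is bounded below as long as $f(z)$ stays away from $\mathbb Z[i]$.

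We use the classical description of a covering map at a puncture. A covering of $\Omega$ by the upper half-plane can be written as $\chi(e^{2\pi i\tau})$, where $\chi:\D\to\Omega\cup\{0\}$ is holomorphic and its only zero is a simple one at $0$. Fix $\kappa$ so large that $\chi$ is univalent near $\{|q|\le e^{-\kappa}\}$ and
$$
U:=\chi(\{|q|<e^{-\kappa}\})\subseteq\{|w|<1/4\}.
$$
For $\omega\in\mathbb Z[i]$, each component $H$ of $f^{-1}(\omega+U)$ is then a horodisc. More precisely, there are $\mu_H>0$ and $\xi_H,\gamma_H\in\T$ such that
$$
H=\{|S_H|<e^{-\kappa}\},\qquad f=\omega+\chi\circ S_H\ \text{ on }\D,\qquad
S_H(z):=\gamma_H\exp\Bigl(-\mu_H\frac{\xi_H+z}{\xi_H-z}\Bigr).
$$
These horodiscs are pairwise disjoint and do not contain $0$. Thus $\mu_H\le\kappa$, the diameter of $H$ is $2\mu_H/(\kappa+\mu_H)\simeq\mu_H$, and $\sum\mu_H^2<\infty$. Let $\mathcal H$ be the family of those $H$ with $\omega=0$.

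The range of $\chi$ contains no large discs, so $\chi\in\B$, and hence $\psi(q):=\chi(q)/q$ belongs to $\B$. For $H\in\mathcal H$ we have $f/S_H=\psi\circ S_H$. By the Schwarz--Pick lemma,
\begin{equation}\label{quot}
\|f/S_H\|_*\lesssim1,\qquad\text{and also}\qquad|f/S_H|\lesssim1\ \text{ on }H.
\end{equation}

\smallskip
\noindent\emph{Step 2: The total mass of the atoms.}
We claim that, for small $\varepsilon>0$,
\begin{equation}\label{atoms}
\sum_{H\in\mathcal H,\ \mu_H\ge\varepsilon}\mu_H\ge\frac12\log\log\frac1\varepsilon-C.
\end{equation}
For $\rho$ close to $1$, put $n:=\log\frac1{1-\rho}$, $b:=\frac12\log n$ and
$$
h:=(b-\log^+|f|)^+,\qquad V(x):=\int_{-\infty}^x(x-y)e^{2y}(b-y^+)^+\,dy.
$$
Then $0\le V(x)\le\frac n4(1+(x-b)^+)\le\frac14(n+e^{2x})$, and the Laplacian of $V(\log|f|)$ is $h|f'|^2$. Also, $\log(\rho/|z|)\ge(1-|z|)/2$ for $|z|<\rho^2$. Green's formula on $\{|z|<\rho\}$ and \eqref{L2} therefore give
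\begin{equation}\label{energy}
\int_{|z|<\rho^2}h(z)\,(1-|z|)^2|f'(z)|^2\,\frac{dA(z)}{1-|z|}\lesssim n.
\end{equation}

The factor $(1-|z|)^2|f'(z)|^2$ can be removed. It is bounded below outside the smaller horodiscs $H':=\{|S_H|<e^{-2\kappa}\}$, where now all $\omega$ are allowed. Suppose that $H'$ meets $\{|z|<\rho^2\}$. The segment joining the points of $\partial H$ and $\partial H'$ nearest to $0$ is the diameter of a disc $O_H\subseteq(H\setminus H')\cap\{|z|<\rho^2\}$ of radius $\simeq\mu_H$. Thus
$$
\int_{H'}\frac{dA}{1-|z|}\lesssim\mu_H\lesssim\int_{O_H}\frac{dA}{1-|z|}.
$$
The oscillation of $h$ on $H$ is at most $1$, so
$$
\int_{H'}\frac{h\,dA}{1-|z|}\lesssim\int_{O_H}\frac{(h+1)\,dA}{1-|z|}.
$$
Summing over $H$ and using \eqref{energy}, we get
$$
\int_{|z|<\rho^2}\frac{h\,dA}{1-|z|}\lesssim n\simeq\int_{|z|<\rho^2}\frac{dA}{1-|z|}.
$$

Consequently $h$ has mean $O(1)$ on some circle $|z|=\rho'<\rho$, and $\log^+|f|$ has mean at least $b-C$ there. Since $\log|f|$ is harmonic, the same holds for $\log^+(1/|f|)$. On the other hand,
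$$
\log^+\frac1{|f(z)|}\le C+\sum_{H\in\mathcal H}\mu_HP_z(\xi_H)\one_H(z).
$$
Only horodiscs with $\mu_H\gtrsim1-\rho$ meet the circle. Integrating over it proves \eqref{atoms}.

\smallskip
\noindent\emph{Step 3: Distribution of the radii.}
Choose $0<c\le1/2$ so small that
\begin{equation}\label{inside}
\xi_H\in I\ \text{ and }\ |I|\le c\mu_H\quad\Longrightarrow\quad z_I\in H.
\end{equation}
List the $H\in\mathcal H$ with $\mu_H\le c$ as $H_1,H_2,\dots$, with masses $\mu_1\ge\mu_2\ge\cdots$. Only finitely many horodiscs are omitted. By \eqref{atoms} and $\sum\mu_j^2<\infty$,
$$
\sum_{\mu_j^2\ge\varepsilon}(\mu_j-\mu_j^2)\ge\frac12\log\log\frac1\varepsilon-C_1
$$
for small $\varepsilon$. Put $\ell_k:=\log(1/t_k)$ and $\Sigma_k:=\ell_1+\dots+\ell_k$. For large $k$, \eqref{GNW} gives $k\ell_k\le\Sigma_k\le\sqrt k$, so that $k\le\ell_k^{-2}$. Using \eqref{GNW} again,
$$
\Sigma_k\le\frac12\log\log\frac1{\ell_k}+C_2,
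$$
where $C_2$ depends on the radii. Fix a large $k_0$ with $\Sigma_{k_0}>C_1+C_2$.

Cut $(0,\infty)$ into consecutive intervals $A_j$ of lengths $\mu_j-\mu_j^2$. For $k>k_0$, define $j(k)$ by $\Sigma_k-\Sigma_{k_0}\in A_{j(k)}$. The last two displays, with $\varepsilon=\ell_k$, give the first of the inequalities
\begin{equation}\label{pack}
\ell_k\le\mu_{j(k)}^2,\qquad\sum_{k:\,j(k)=j}\ell_k\le\mu_j.
\end{equation}
For the second, the first term of the sum is at most $\mu_j^2$, and the others add up to at most the length of $A_j$. Set $\zeta_k:=\xi_{H_{j(k)}}$ and $Z:=\{t_k\zeta_k\}_{k>k_0}$.

\smallskip
\noindent\emph{Step 4: Exchange of atoms for zeros.}
Choose $\HD$ so that no $\xi_H$ is an endpoint. Let $r$ be the sequence given by Lemma~\ref{limit} for $f$ and the empty zero set. Apply Lemma~\ref{local} to $(f/S_H)_\rho$ and pass to the limit. By \eqref{quot},
\begin{equation}\label{room}
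r_Ie^{\mu_H/|I|}\lesssim1\qquad\text{if }H\in\mathcal H,\ \xi_H\in I\text{ and }z_I\in H.
\end{equation}
Define
$$
\eta(I):=\sum\bigl\{\ell_k:\ k>k_0,\ \zeta_k\in I,\ 1-t_k>|I|\bigr\},\qquad
\widetilde r_I:=r_Ie^{\eta(I)/|I|}.
$$
Since $\eta(I_-)+\eta(I_+)=\eta(I)+|I|m_I$, the sequence $\widetilde r$ satisfies \eqref{J} for $Z$.

If $\eta(I)=0$, then $\widetilde r_I=r_I$ and $D_I(\widetilde r)\le D_I(r)$. If an index $k$ contributes to $\eta(I)$, then $|I|<\ell_k\le c\mu_{j(k)}$, so $z_I\in H_{j(k)}$ by \eqref{inside}. By disjointness, all contributing indices have the same $j(k)$. Hence $\widetilde r_I\lesssim1$ by \eqref{pack} and \eqref{room}.

It follows that $[\widetilde r\,]<\infty$, and $Z$ is a Bloch zero set by Theorem~\ref{main}. Multiplication by a polynomial supplies the first $k_0$ zeros. This proves (i).

\subsection{Proof of Theorem~\ref{moduli}: Random arguments}

Let $Z:=\{t_k\zeta_k\}$. Say that $k$ has generation $n$ if $1-2^{-n}\le t_k<1-2^{-n-1}$, and let $2^np_n$ be the number of such $k$. Then $\sum p_n=\infty$. For $|I|=2^{-n}$, let $X_I$ be the least $j\ge0$ such that the ancestor of $I$ of length $2^j|I|$ contains some $\zeta_k$ of generation $n$. Put $X_I:=\infty$ if $p_n=0$. Each point in $Q_I^{\up}$ adds at least $1/2$ to $m_I$. By independence,
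\begin{equation}\label{prob}
\mathbb P(X_I>j)\le e^{-2^jp_n}\quad(j=0,1,\dots),\qquad\E e^{-m_I}\le e^{-p_n/3}.
\end{equation}

Consider the recursion
$$
R_I=\min\Bigl\{1+n,\ \ 1+X_I,\ \ e^{-m_I}\frac{R_{I_-}+R_{I_+}}2\Bigr\},\qquad|I|=2^{-n}.
$$
Run it upward from the value $1+n_0$ on the arcs of length $2^{-n_0}$. The results decrease as $n_0\to\infty$, and their limit $R$ solves the recursion. If $r$ is $Z$-admissible, Lemma~\ref{lip} gives $r_I\le\min\{r_\T+12n,\,19+24X_I\}$. By \eqref{J} and induction, a small multiple of $r$ is then at most $R$. So by Theorem~\ref{main} it suffices to show that $\E R_\T=0$.

By rotation invariance, $b_n:=\E R_I$ depends only on $n$. The pair $(m_I,X_I)$ is determined by generation $n$, and $R_{I_\pm}$ by later generations. Independence, concavity and \eqref{prob} give
\begin{equation}\label{bn}
b_n\le e^{-p_n/3}b_{n+1},\qquad b_n\le\E\min\{1+X_I,b_{n+1}\}.
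\end{equation}
Suppose that $b_0>0$. Then $b_n\uparrow\infty$. For large $n$, take $j:=\lfloor b_{n+1}\rfloor-2$. By \eqref{bn} and \eqref{prob},
$$
b_{n+1}-b_n\ge\mathbb P(X_I\le j)\gtrsim\min\{1,2^{b_{n+1}}p_n\}.
$$
Moreover $b_n\le1+\E X_I\le C+\log_2^+(1/p_n)$, that is, $2^{-b_n}\gtrsim\min\{1,p_n\}$. Therefore
$$
2^{-b_n}-2^{-b_{n+1}}\gtrsim2^{-b_n}\min\{1,2^{b_{n+1}}p_n\}\ge\min\{2^{-b_n},p_n\}\gtrsim\min\{1,p_n\}.
$$
The left side is summable and the right side is not. This contradiction proves (ii). \qed

\section{Proof of Theorem~\ref{cyclic}}\label{s5}

For a zero-free $f\in\B$, define
\begin{align*}
\Lambda(f)&:=\sup\bigl\{|g(0)|:\ g\in fH^\infty,\ \|g\|_*\le1\bigr\},\\
\Gamma^*(f)&:=\sup\bigl\{r_\T:\ r\text{ is $\emptyset$-admissible and }r\le Ms(f)\text{ for some }M\bigr\}.
\end{align*}
By Lemma~\ref{perron}, $\Gamma^*(f)$ is the double limit in the theorem.

\begin{lem}\label{compare}
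$\Lambda(f)\simeq\Gamma^*(f)$.
\end{lem}

\begin{proof}
Let $g=\phi f$, where $\phi\in H^\infty$, $g(0)\ne0$ and $\|g\|_*\le1$. Then
$$
r(g_\rho)=r(\phi_\rho)\,r(f_\rho)\le\|\phi\|_\infty\,r(f_\rho)
$$
entrywise. Lemma~\ref{limit}, applied to $g$ and the sequence $\rho_j$ in \eqref{sf}, gives $|g(0)|\lesssim\Gamma^*(f)$.

Conversely, let $r\le Ms(f)$ be $\emptyset$-admissible. The functions $f_n$ in \eqref{fn} are outer, with $|f_n(0)|=r_\T$ and $\|f_n\|_*\lesssim1$. Since $r'\le r$, they satisfy $|f_n|\le M|G_n|$, where $G_n$ is outer with modulus $s_I(f)$ on each dyadic arc $I$ of length $2^{-n}$. If $|G_n|\to|f|$ pointwise, then a subsequential limit of $\{f_n\}$ belongs to $fH^\infty$, and $r_\T\lesssim\Lambda(f)$ follows.

To prove this convergence, fix $z\in\D$ and allow constants to depend on $f$ and $z$. Let $u:=\log|f_\rho|$ on $\T$, and let $E_k$ denote averaging over the dyadic arcs of length $2^{-k}$. Lemma~\ref{local} gives $E_ku\le C\log(2+k)$, while $\int u\,d\sigma=\log|f(0)|$. Hence $\|E_ku\|_{L^1}\le C\log(2+k)$, uniformly in $\rho$. It follows that
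\begin{align*}
\Bigl|\log|f(\rho z)|-\int_\T P_zE_nu\,d\sigma\Bigr|
&\le\sum_{k\ge n}\Bigl|\int_\T(P_z-E_kP_z)(E_{k+1}u-E_ku)\,d\sigma\Bigr|\\
&\le C\sum_{k\ge n}2^{-k}\log(3+k).
\end{align*}
Letting $\rho=\rho_j\to1$ bounds $\bigl|\log|f(z)|-\log|G_n(z)|\bigr|$ by the same tail, which tends to $0$.
\end{proof}

It remains to show that $f\in\B_0\cup H^\infty$ is weak-star cyclic if and only if $\Lambda(f)=\infty$. Let $\mathcal M_f$ be the weak-star closure of the polynomial multiples of $f$. It is invariant under multiplication by $z$. Recall that a bounded sequence in $\B$ converges weak-star if it converges pointwise. We need the fact that
\begin{equation}\label{solid}
\phi\in H^\infty\ \text{ and }\ f,\phi f\in\B\quad\Longrightarrow\quad\phi f\in\mathcal M_f;
\end{equation}
compare \cite{BS}. To check it, note that $\phi_\rho f\in\mathcal M_f$, since the Taylor polynomials of $\phi_\rho$ converge in $C^1(\overline\D)$. Next, $\phi_\rho f=(\phi f)_\rho+\phi_\rho(f-f_\rho)$ is bounded in $\B$, because
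$$
(1-|z|)|(\phi_\rho)'(z)||f(z)-f(\rho z)|
\lesssim\|\phi\|_\infty\|f\|_*\frac{1-|z|}{1-\rho|z|}\log\frac{1-\rho|z|}{1-|z|}
\lesssim\|\phi\|_\infty\|f\|_*.
$$
Letting $\rho\to1^-$ proves \eqref{solid}.

If $\Lambda(f)=\infty$, then $1$ is a norm limit of functions in $fH^\infty\cap\B$. By \eqref{solid}, $1\in\mathcal M_f$, so $f$ is weak-star cyclic.

Conversely, let $f$ be weak-star cyclic. If $f\in\B_0$, then $1$ is a norm limit of polynomial multiples of $f$, and $\Lambda(f)=\infty$. If $f\in H^\infty$, we use Wolff's theorem \cite{W}: for each $f\in L^\infty(\T)$ there is an outer function $\psi\in H^\infty\cap VMO$ with $\psi f\in VMO$. In our case $\psi f\in VMOA\subseteq\B_0$. Let $\psi_n$ be outer with modulus $\min\{n,1/|\psi|\}$ and $\psi_n(0)\psi(0)>0$. Then $\psi_n\psi f\to f$ boundedly and pointwise, so $f\in\mathcal M_{\psi f}$ by \eqref{solid}. Hence $\psi f$ is weak-star cyclic, and $\Lambda(f)\ge\Lambda(\psi f)=\infty$. Together with Lemma~\ref{compare}, this proves the theorem. \qed

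\end{document}
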